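\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
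\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Wild Galois groups along subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an algebraic integrable connection, with arbitrary singularities at infinity and with differential Galois group $G$. We prove that, along every subvariety not contained in a fixed proper closed subset, the wild part of the Galois group is normal in $G^\circ$. We also prove a finiteness theorem of Zilber--Pink type for all subvarieties. Thus dense Hodge loci and Hecke correspondences have no irregular counterpart.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

C.~Sabbah introduced polarized wild twistor $\cD$-modules in \cite{Sab}, expecting that they would correspond to semisimple holonomic $\cD$-modules. T.~Mochizuki \cite{Moc} proved this and deduced the conjecture of M.~Kashiwara \cite{Kas}. One consequence is that a semisimple algebraic connection remains semisimple on every subvariety, as a polarized variation of Hodge structure does. The next question suggested by this analogy is that of \emph{Hodge loci}: along which subvarieties does the connection, or one of its tensor constructions, split further? In other words, if $V$ is a connection on $X$ with differential Galois group $G$, for which $Z\subset X$ is the Galois group $G_Z$ of $V_{|Z}$ smaller than $G$?

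For a very general fibre $Z$ of a morphism, it is classical that $G_Z^\circ$ is normal in $G^\circ$. The difficulty comes from isolated subvarieties of unbounded degree. In Hodge theory these can be Zariski dense, as Noether--Lefschetz loci and modular correspondences show. Building on the algebraicity theorem of \cite{CDK}, G.~Baldi, B.~Klingler and E.~Ullmo \cite{BKU} excluded such density, in positive period dimension, for integral variations of level at least three with simple adjoint Mumford--Tate group (see also \cite{BU,BUr}). These results rely on a lattice and on a Hodge filtration, and a wild twistor $\cD$-module has neither. The Ax--Schanuel theorem of \cite{BCFN} does apply to irregular connections, but it takes the subvarieties where the Galois group drops as given. They have been listed in particular cases, for instance in \cite{BKKP}. We know of no general finiteness result for them in the irregular case.

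The purpose of this article is to answer the question for the irregular part of an \emph{arbitrary} connection. Let $I_Z\subset G_Z$ be the \emph{wild subgroup}, that is, the smallest normal subgroup such that the representations of $G_Z/I_Z$ have regular singularities. Our main result (Theorem~\ref{th:main}) has two parts.
\begin{itemize}
\item \emph{There is a dense Zariski open set $U\subset X$ such that $I_Z$ is normal in $G^\circ$ for every subvariety $Z$ which meets $U$.}
\item \emph{Every subvariety $Z\subset X$ lies in a subvariety $F$ of bounded degree such that $I_Z$ is normal in $I_F$ and $I_F/I_Z$ is a torus.}
\end{itemize}
We assume neither semisimplicity, nor a rational structure, nor anything about the degree of $Z$ or its position at infinity.

Suppose for instance that $V$ is irregular and that $\Lie G$ is simple. Then, on any subvariety meeting $U$, the Galois group is finite or contains $G^\circ$ (Corollary~\ref{cor:simple}). In the second case every $G^\circ$-irreducible tensor construction stays \emph{simple}, whereas Kashiwara's conjecture only makes it semisimple. We also obtain that such a connection on a curve is compatible with only finitely many correspondences (Corollary~\ref{cor:hecke}), and a Lefschetz theorem for $H^1$ in which no ampleness is required (Corollary~\ref{cor:H1}).

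The proof uses a deformation of $V$ in which all exponential factors are multiplied by $1+\eps$. This is a formal version of the deformation that Mochizuki uses to construct twistor $\cD$-modules from wild harmonic bundles \cite[Chap.~4]{Moc}. We show in \S\ref{sec:rescale} that it detects the regular solutions: their Taylor coefficients span a finite dimensional complex vector space. The deformation is transcendental in $\eps$, but it is defined over a finitely generated field, and finite dimensionality means boundedness at each place of that field. In \S\ref{sec:transfer} we show that boundedness along a subvariety is governed by finitely many closed $1$-forms. It therefore propagates from any subvariety to a fibre of one of finitely many fibrations. This step was suggested by the decomposition of $p$-adic differential equations according to radii of convergence \cite{DR}, and by Chudnovsky's theorem on $G$-functions \cite[Chap.~VI]{And}. Mochizuki's semisimplicity theorem then converts the statement on solutions into one on groups.

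\begin{remark*}
The open set and the degree bound are not effective. We prove nothing about the regular quotient $G_Z/I_Z$, for which the analogous statements are false (Example~\ref{ex:legendre}).
\end{remark*}

\section{Preliminaries}

\subsection{The wild subgroup}\label{subsec:wild}
Varieties are irreducible and quasi-projective over $\CC$, and subvarieties are locally closed. A \emph{connection} on a smooth variety is an algebraic vector bundle with an integrable connection. Restriction to a singular subvariety means restriction to its smooth locus. A connection is \emph{regular} if its pull-back to every smooth curve has regular singularities at infinity \cite{Del}. Every connection $T$ has a largest regular subconnection $T^\reg$. Its formation commutes with \'etale pull-back: subconnections extend uniquely from dense open sets, and Galois descent handles finite coverings.

Let $V$ be a connection on $X$. We denote by $G$ the Tannaka group, at some base point, of the tensor category generated by $V$, and we set $\fg=\Lie G$. We identify the representations of $G$ with the objects of this category. A morphism $Z\to X$ defines a closed subgroup $G_Z\subset G$, up to conjugacy. When we compare $G_Z$ and $G_F$ for $Z\subset F$, we use a base point in $Z$. If $Z'\to Z$ is \'etale, then $G_{Z'}^\circ=G_Z^\circ$, and $G$ becomes connected on a finite \'etale covering of $X$ (see \cite{Katz87}).

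Let $C\to Z$ be a morphism from a smooth curve, and let $s$ be a parameter at a point at infinity of $C$. The Levelt--Turrittin decomposition over $\CC(\!(s^{1/e})\!)$ is indexed by \emph{exponential factors} in $s^{-1/e}\CC[s^{-1/e}]$. It is compatible with tensor products, so it defines a conjugacy class of tori in $G_Z$.

\begin{definition}
The \emph{wild subgroup} $I_Z$ is the subgroup of $G_Z$ generated by all these tori.
\end{definition}

It is closed, connected and normal. For any representation $T$ of $G$, the connection $(T_{|Z})^\reg$ corresponds to the space of invariants $T^{I_Z}$. A morphism $Z'\to Z$ gives $I_{Z'}\subset I_Z$, \emph{with equality if it is generically \'etale}. Indeed, in that case both groups have the same invariants in the ring $\cO(G_Z)$, and $G_Z/I_{Z'}$ is affine because $I_{Z'}$ is normal in $G_Z^\circ$.

\subsection{Two results from wild Hodge theory}

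\begin{theorem}[Kedlaya, Mochizuki]\label{th:good}
Let $T$ be a connection on $X$. After replacing $X$ by a variety \'etale over it, there exist a smooth projective compactification $\ov X$, whose boundary $D$ is a simple normal crossing divisor, and a vector bundle $E$ on $\ov X$ extending $T$, with the following property. At each closed point $x\in D$ there is a finite decomposition
\begin{equation}\label{eq:good}
\wh E_x=\bigoplus_\varphi\wh E_\varphi,\qquad\varphi\in\wh\cO_x(*D),\qquad(\nabla-d\varphi)\wh E_\varphi\subset\wh E_\varphi\otimes\Omega^1(\log D).
\end{equation}
\end{theorem}

This is the resolution of turning points (\cite[Th.~16.2.1]{Moc}, \cite{Ked}), followed by a Kawamata covering which removes the ramification. The bundle $E$ is the Deligne--Malgrange lattice (see also \cite{ES}).

\begin{theorem}[Mochizuki]\label{th:ss}
The restriction of a semisimple connection to a subvariety is semisimple.
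\end{theorem}

This is part of Kashiwara's conjecture \cite[\S19.4]{Moc}. Semisimplicity can be checked on a dense open set, so it suffices to treat a smooth hypersurface $\{f=0\}$. The restriction is then the nearby cycle module along $f$, whose monodromy filtration is trivial.

\subsection{Two lemmas on algebraic groups}
We call a closed subgroup $H\subset G$ \emph{admissible} if it acts semisimply on every semisimple representation of $G$. By Theorem~\ref{th:ss}, $G_Z$ is admissible for each subvariety $Z$, and hence so is its normal subgroup $I_Z$. Let $P=\bigwedge^\bullet\fg$, let $P^{\mathrm{ss}}$ be its semisimplification as a $G$-module, and set
\[
T_G=P\otimes(P^{\mathrm{ss}})^\vee.
\]

\begin{lemma}\label{lem:chevalley}
Let $H\subset H'$ be closed subgroups of $G$. Assume that $H$ is admissible and that $T_G^H=T_G^{H'}$.
\begin{enumerate}
\item Every $H$-stable subspace of $\fg$ is $H'$-stable.
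\item If $H$ and $H'$ are connected, then $H$ is normal in $H'$ and $H'/H$ is commutative.
\end{enumerate}
\end{lemma}

\begin{proof}
An $H$-stable subspace defines a line $\ell\subset P$ on which $H$ acts by a character $\chi$. By admissibility, $\chi$ is a direct summand of $P^{\mathrm{ss}}$ as an $H$-module. So $H$ acts by $\chi^{-1}$ on some line $\ell'\subset(P^{\mathrm{ss}})^\vee$. Then $H$, and hence $H'$, fixes $\ell\otimes\ell'$. Therefore $H'$ stabilizes $\ell$, which proves (1).

In (2), it follows that $\fh=\Lie H$ is an ideal of $\fh'=\Lie H'$. For $\xi\in\fh'$, the space $\fh+\CC\xi$ is then $H$-stable, hence $H'$-stable. If $\xi,\eta\in\fh'$ are independent modulo $\fh$, we get $[\xi,\eta]\in(\fh+\CC\xi)\cap(\fh+\CC\eta)=\fh$.
\end{proof}

\begin{lemma}\label{lem:frattini}
Let $H\subset N\subset N'$ be connected linear algebraic groups, each normal in the next. If $H$ is generated by tori, then $H$ is normal in $N'$.
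\end{lemma}

\begin{proof}
Let $\Theta$ be a maximal torus of $H$. Then $H$ is the normal closure of $\Theta$ in $N$. Let $\Theta'\supset\Theta$ be a maximal torus of $N$. By the conjugacy of maximal tori, $N'$ is the product of $N$ and of the normalizer of $\Theta'$. Since $N'$ is connected, we may replace this normalizer by its identity component, which centralizes $\Theta'$. Both factors then normalize $H$.
\end{proof}

\subsection{Closed forms and fibrations}
The first lemma is a form of the theory of generalized Albanese varieties (compare \cite{FW}). We say that a form vanishes on a subvariety if its pull-back is zero.

\begin{lemma}\label{lem:albanese}
Let $\Omega$ be a finite set of closed algebraic $1$-forms on a smooth affine variety $Y$. There is a morphism $q:Y\to B$ such that, for every smooth subvariety $W\subset Y$, the forms of $\Omega$ all vanish on $W$ if and only if $q$ is constant on $W$.
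\end{lemma}

\begin{proof}
The morphism from $Y$ to its semi-abelian Albanese variety $A$ induces an isomorphism on $H^1_\dR$. Let $A^\natural\to A$ be the pull-back of the universal vector extension of the abelian quotient of $A$. Every class in $H^1_\dR(A^\natural)=H^1_\dR(A)$ is represented by an invariant form. As $Y$ is affine, $Y\to A$ lifts to $A^\natural$. So each $\omega\in\Omega$ is the pull-back of an invariant form, up to an exact form. Adding one factor $\mathbb G_a$ for each $\omega$, we get a morphism $\alpha:Y\to\Gamma$ to a commutative algebraic group such that $\omega=\alpha^*\eta_\omega$ with $\eta_\omega$ invariant.

Let $\Gamma'$ be the largest connected algebraic subgroup on which all the $\eta_\omega$ vanish, and let $q$ be the composite $Y\to\Gamma/\Gamma'$. If $q$ is constant on $W$, the forms vanish on $W$. Conversely, the subgroup generated by $\alpha(W)-\alpha(W)$ is the image of the morphism $\sum_i(\alpha(w_i)-\alpha(w'_i))$ defined on some power of $W$. If the forms vanish on $W$, this morphism kills the $\eta_\omega$. By generic smoothness, its image lies in $\Gamma'$.
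\end{proof}

By a \emph{fibration} we mean a smooth surjective morphism of smooth varieties with irreducible fibres.

\begin{lemma}\label{lem:fixed}
Let $q:Y\to B$ be a fibration and let $T$ be a connection on $Y$. After shrinking $B$, there is a subconnection $T'\subset T$ whose restriction to each fibre $F$ is the subbundle spanned by the algebraic horizontal sections of $T_{|F}$.
\end{lemma}

\begin{proof}
The relative de~Rham cohomology sheaves $\mathcal H^i$ of $T$ are holonomic $\cD_B$-modules \cite[Th.~3.2.3]{HTT}. After shrinking $B$, they are all $\cO_B$-locally free. Since the relative de~Rham complex has $\cO_B$-flat terms, they then commute with restriction to fibres. Take $T'=q^*\mathcal H^0$.
\end{proof}

\section{Rescaling the exponential factors}\label{sec:rescale}

In this section $T$, $X$, $\ov X$, $D$ and $E$ are as in the conclusion of Theorem~\ref{th:good}. We set $A_n=\CC[\eps]/(\eps^n)$ and $L=\CC(\!(\eps)\!)$.

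\subsection{Construction of the deformation}

\begin{proposition}\label{prop:deform}
There exist a vector bundle $\cT$ on $X\times\Spec\CC[\![\eps]\!]$, with an integrable connection relative to $\CC[\![\eps]\!]$, and compatible horizontal isomorphisms $\cT/\eps^n\cT\simeq T\otimes A_n$, such that the following holds for every morphism $\gamma:C\to X$ from a smooth curve.
\begin{enumerate}
\item\label{deform1} At each point at infinity of $C$, the exponential factors of $\gamma^*\cT_L$ have the form $(1+\eps)\psi$ with $\psi\in s^{-1}\CC[s^{-1}]$.
\item\label{deform2} If $R\subset\gamma^*T$ is a regular subconnection, there is a horizontal morphism $\iota:R\otimes\CC[\![\eps]\!]\to\gamma^*\cT$ which reduces to the inclusion modulo each $\eps^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N$ such that $\nabla E\subset E\otimes\Omega^1(\log D)(ND)$. Then each $\varphi$ in \eqref{eq:good} belongs to $\wh\cO_x(ND)$. For a closed point $x\in D$, let $\Phi_x$ be the meromorphic endomorphism of $\wh E_x$ which acts by $\varphi$ on $\wh E_\varphi$. Fix $n$ and set
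\[
\Lambda_x=\exp(\eps\Phi_x)(\wh E_x\otimes A_n)\subset\wh E_x(nND)\otimes A_n.
\]

\subsubsection*{Step one: the $\Lambda_x$ are the completed stalks of a vector bundle}
Let $D_i$ be a component of $D$. Choose \'etale coordinates $(t,t_2,\dots)$ on a Zariski open set meeting $D_i$, with $D_i=\{t=0\}$, and let $x$ be a closed point of $D_i$ in this chart. Let $O_i$ and $O_{i,x}$ be the completed localizations of $\cO_x$ and of $\wh\cO_x$ at the prime $(t)$. We have $O_i=\kappa[\![t]\!]$ and $O_{i,x}=\kappa'[\![t]\!]$, where $\kappa\subset\kappa'$ are the kernels of $\partial_t$.

Consider the Levelt--Turrittin decomposition of $(E\otimes\kappa(\!(t)\!),\nabla_{\partial_t})$. Let $\Phi_i$ act on each summand by its exponential factor. By uniqueness of the decomposition, $\Phi_i$ is defined over $\kappa(\!(t)\!)$ and is compatible with extension of $\kappa$. So, over $\kappa'(\!(t)\!)$, it acts on $\wh E_\varphi$ by the polar part of $\varphi$ with respect to $t$. Therefore $\Phi_x-\Phi_i$ commutes with $\Phi_x$ and preserves $E\otimes O_{i,x}$. Setting $\Lambda_i=\exp(\eps\Phi_i)(E\otimes O_i\otimes A_n)$, we get
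\begin{equation}\label{eq:compat}
\Lambda_i\otimes_{O_i}O_{i,x}=\Lambda_x\otimes_{\wh\cO_x}O_{i,x}.
\end{equation}
Any two charts share a closed point of $D_i$, and $O_{i,x}$ is faithfully flat over $O_i$. Hence $\Lambda_i$ does not depend on the chart, and \eqref{eq:compat} holds for all $x\in D_i$.

The quotient $Q_i=(E(nND)\otimes O_i\otimes A_n)/\Lambda_i$ has finite length over $O_i$. Let $E_n$ be the coherent subsheaf of $E(nND)\otimes A_n$ formed by the sections whose image in each $Q_i$ is zero. The map $Q_i\otimes_{\cO_x}\wh\cO_x\to Q_i\otimes_{O_i}O_{i,x}$ is injective: by d\'evissage this reduces to the fact that $\wh\cO_x/(t)$ is a domain. By flatness and \eqref{eq:compat}, the completed stalk of $E_n$ at $x$ therefore consists of the elements which lie in $\Lambda_x\otimes O_{i,x}$ for all $D_i$ through $x$. As $\Lambda_x$ is free over the normal ring $\wh\cO_x$, this stalk is $\Lambda_x$. Thus $E_n$ is locally free over $\cO_{\ov X}\otimes A_n$, and $E_{n+1}/\eps^nE_{n+1}=E_n$.

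\subsubsection*{Step two: algebraization}
On $\wh E_\varphi\otimes A_n$ we have
\begin{equation}\label{eq:conj}
\exp(-\eps\Phi_x)\circ\nabla\circ\exp(\eps\Phi_x)=\nabla+\eps\,d\varphi.
\end{equation}
Hence $\nabla E_n\subset E_n\otimes\Omega^1(\log D)(ND)$, with $N$ independent of $n$. By Grothendieck's existence theorem \cite[\S5]{EGA}, the $E_n$ are the reductions of a vector bundle $\cE$ on $\ov X\times\Spec\CC[\![\eps]\!]$. The connections, viewed as linear maps on $1$-jets, algebraize too. The resulting connection is integrable because its reductions are. We let $\cT$ be the restriction of $\cE$ to $X\times\Spec\CC[\![\eps]\!]$.

\subsubsection*{Step three: restriction to curves}
Extend $\gamma$ to $\ov C\to\ov X$, where $\ov C$ is smooth and projective. Only the points $c$ with $x=\gamma(c)\in D$ matter. By \eqref{eq:conj}, the completion of $\gamma^*\cE$ at $(c,\eps=0)$ is isomorphic to $\bigoplus_\varphi(\gamma^*\wh E_\varphi)[\![\eps]\!]$, with connection $\nabla+\eps\,d(\gamma^*\varphi)$. Extending scalars from $\CC[\![\eps,s]\!]$ to $L(\!(s)\!)$ gives \eqref{deform1}.

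Let $\ov R$ be the subbundle of $\gamma^*E$ which extends $R$. As $R$ is regular, the completion of $\ov R$ at $c$ lies in the sum of the $\gamma^*\wh E_\varphi$ for which $\gamma^*\varphi$ has no pole. On this sum, $\exp(\eps\gamma^*\Phi_x)$ is an automorphism of the lattice. So $\ov R\otimes A_n\subset\gamma^*E_n$ for all $n$. The existence theorem on $\ov C$ algebraizes these inclusions, which gives \eqref{deform2}.
\end{proof}

\subsection{Finite vectors}

\begin{definition}\label{def:finite}
Let $X_0$ be a smooth affine variety, let $K$ be any field containing $\CC$, and let $\mathcal M$ be a connection on $X_0\times\Spec K$. Let $W\to X_0$ be a morphism from a smooth complex variety and let $w\in W(\CC)$, with $\wh\cO_{W,w}=\CC[\![u]\!]$. A vector $a$ in the fibre $\mathcal M_w$ is the initial value of a unique formal horizontal section $z_a$ along $W$. We say that $a$ is \emph{finite along $W$} if
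\[
\langle\xi,z_a\rangle\in K\otimes_\CC\CC[\![u]\!]\subset K[\![u]\!]
\]
for every global section $\xi$ of $\mathcal M^\vee$. Equivalently, the Taylor coefficients of each $\langle\xi,z_a\rangle$ span a finite dimensional $\CC$-subspace of $K$. Such vectors form a $K$-subspace $\Fin(W,w)$ of $\mathcal M_w$.
\end{definition}

We apply this to $\cT_L$ on an affine open set $X_0\subset X$. The fibre of $\cT$ at a complex point $w$ is $T_w[\![\eps]\!]$, so it contains $T_w$.

\begin{proposition}\label{prop:finreg}
Let $W\to X_0$ and $w$ be as above, and let $a\in T_w$.
\begin{enumerate}
\item\label{finreg1} If $W$ is a curve and $a\in(T_{|W})^\reg_w$, then $a$ is finite along $W$.
\item\label{finreg2} If $a$ is finite along $W$, then $a\in(T_{|W})^\reg_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z^0$ be the formal horizontal section of $T_{|W}$ with initial value $a$. In case \eqref{finreg1}, apply Proposition~\ref{prop:deform}\eqref{deform2} to $R=(T_{|W})^\reg$. Then $z_a=\iota(z^0)$, so $\langle\xi,z_a\rangle=\langle\iota^*\xi,z^0\rangle$. We conclude because $\iota^*\xi\in L\otimes\Gamma(W,R^\vee)$ and $z^0$ has complex coefficients.

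For \eqref{finreg2}, we may assume that $W$ is affine. The map
\[
h:\Gamma(W_L,\cT_L^\vee)\longrightarrow L\otimes_\CC\CC[\![u]\!],\qquad\xi\longmapsto\langle\xi,z_a\rangle,
\]
is $L\otimes\cO(W)$-linear and commutes with vector fields on $W$. Let $M\subset\CC[\![u]\!]$ be the $\cO(W)$-module spanned by the series $(\beta\otimes1)h(\xi)$, where $\beta:L\to\CC$ is any $\CC$-linear form. It is stable under vector fields. It is finitely generated, because the source of $h$ is so and each $h(\xi)$ is a finite sum of tensors. Hence $M$ is a \emph{complex} connection on $W$, and $h$ is a horizontal morphism from $\cT_L^\vee$ to $M_L$.

We claim that $M$ is regular. Pull back to a curve, complete at a point at infinity, and let $\mathrm{pr}$ be the projection of $M\otimes\CC(\!(s)\!)$ onto its purely irregular part. The exponential factors of this part are nonzero and have complex coefficients. By Proposition~\ref{prop:deform}\eqref{deform1}, none of them is an exponential factor of $\cT_L^\vee$. Hence $\mathrm{pr}\circ h=0$ over $L(\!(s)\!)$. Write $h(\xi)=\sum_jb_j\otimes m_j$, with $b_j\in L$ linearly independent over $\CC$. Since $L\otimes_\CC\CC(\!(s)\!)\to L(\!(s)\!)$ is injective, we get $\mathrm{pr}(m_j)=0$. The $m_j$ generate $M$ when $\xi$ varies, so $\mathrm{pr}=0$. This proves the claim.

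Any section $\xi_0$ of $T^\vee$ on $W$ lifts to a section $\xi$ of $\cT^\vee$. The series $h(\xi)$ has coefficients in $\CC[\![\eps]\!]$ and reduces to $\langle\xi_0,z^0\rangle$ modulo $\eps$. Taking for $\beta$ the constant term, we see that $\xi_0\mapsto\langle\xi_0,z^0\rangle$ maps $T^\vee_{|W}$ into $M$. Its image is thus a regular quotient of $T^\vee_{|W}$. The dual of this quotient is a regular subconnection of $T_{|W}$ whose fibre at $w$ contains $a$.
\end{proof}

\section{A transfer theorem for finite vectors}\label{sec:transfer}

This section is independent of the construction of $\cT$. Its main result is:

\begin{theorem}\label{th:transfer}
Let $X_0$, $K$ and $\mathcal M$ be as in Definition~\ref{def:finite}. There exist an affine variety $Y$ \'etale over $X_0$, and finite sets $\Omega_1,\dots,\Omega_m$ of closed algebraic $1$-forms on $Y$, with the following property. For a smooth subvariety $W\subset Y$, set
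\[
J(W)=\{j\mid\text{all the forms of $\Omega_j$ vanish on $W$}\}.
\]
If two smooth subvarieties $W,W'$ pass through $y$ and $J(W)=J(W')$, then $\Fin(W,y)=\Fin(W',y)$.
\end{theorem}

In \S\ref{subsec:wkb} we describe a connection near one place of the field of coefficients. In \S\ref{subsec:places} we combine this information over all places.

\subsection{Formal decomposition with respect to a parameter}\label{subsec:wkb}
Assume that $X_0$ has \'etale coordinates, with vector fields $\partial_i$. Let $A_0$ be the coordinate ring of $X_0\times\Delta$, where $\Delta$ is a smooth affine variety, and let $\kappa$ be an algebraic closure of its fraction field. For $e\geq1$, let $\FF_e$ be the union of the rings $A(\!(\lambda^{1/e})\!)$, where $A$ runs over the \'etale $A_0$-subalgebras of $\kappa$. A nonzero series becomes invertible once its leading coefficient is inverted. So $\FF_e$ is a discretely valued field with residue field $\kappa$. We set $\FF=\bigcup_e\FF_e$.

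The $\partial_i$ act on the coefficients and do not decrease the order in $\lambda$. Forms and connections are taken in the directions of $X_0$ only. The next lemma is the classical formal reduction of singular perturbation theory \cite{Was}. We prove it because we need all the coefficients to be regular on a single \'etale open set.

\begin{lemma}\label{lem:wkb}
A finite dimensional $\FF$-vector space with an integrable connection has a basis in which the connection matrix is block diagonal, with blocks $\omega_j\id+B_j$. Here $B_j$ has no pole in $\lambda$, and $\omega_j$ is a closed $1$-form involving only negative powers of $\lambda$.
\end{lemma}

\begin{proof}
We argue by induction on the rank $n$, and we enlarge $e$ and $A$ whenever needed. Let $B$ be the connection matrix in some basis. The form $\tr B$ is closed, and so is its polar part in $\lambda$. After subtracting $(\tr B/n)\id$, we may therefore assume that $\tr B=0$.

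For each $i$, choose a cyclic vector $v$ for $\nabla_i=\nabla_{\partial_i}$, write $\nabla_i^nv=\sum_{k<n}a_k\nabla_i^kv$, and let $\rho_i\geq0$ be minimal such that $\ord a_k+(n-k)\rho_i\geq0$ for all $k$. The vectors $(\lambda^{\rho_i}\nabla_i)^kv$ span a lattice stable under $\lambda^{\rho_i}\nabla_i$. If $\rho_i>0$, the reduction of this operator is $\kappa$-linear and not nilpotent.

Set $\rho=\max_i\rho_i$ and $\delta_i=\lambda^\rho\nabla_i$. These operators commute, and each preserves some lattice. So, for any lattice $\Lambda_0$ over the valuation ring of $\FF_e$, the sum $\Lambda=\sum_\alpha\delta^\alpha\Lambda_0$ is a lattice stable under all of them. If $\rho=0$, a basis of $\Lambda$ has the required property.

Assume that $\rho=\rho_i>0$, and let $\theta$ be the reduction of $\delta_i$ on $\Lambda$. Nilpotence of the reduction means that the powers of $\delta_i$ tend to zero, and this does not depend on the stable lattice. Hence $\theta$ is not nilpotent. A base change $g$ adds $d\log\det g$ to $\tr B$, and this form has no pole in $\lambda$. Hence $\tr\theta=0$. It follows that $\theta$ has two distinct eigenvalues.

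Choose a basis of $\Lambda$ in which $\theta=\theta'\oplus\theta''$, where the two blocks have disjoint spectra. We may assume that the matrix of $\delta_i$ has entries in $A[\![\lambda^{1/e}]\!]$ and that $[\theta,\cdot]$ is invertible over $A$ on off-diagonal blocks. A base change $\id+\lambda^{k/e}g_k$ alters this matrix by $\lambda^{k/e}[\theta,g_k]$, up to terms of higher order. An infinite product of such base changes converges in $\mathrm{GL}_n(A[\![\lambda^{1/e}]\!])$ and makes $\delta_i$ block diagonal.

The off-diagonal blocks of any other $\delta_l$ are $\FF$-linear maps which commute with $\delta_i$. If one of them were nonzero, its leading term would intertwine $\theta'$ and $\theta''$, which is impossible. So the connection splits, and we conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{th:transfer}}\label{subsec:places}
We may shrink $X_0$ so that it has \'etale coordinates. The connection $\mathcal M$ is defined over a subfield $K_0\subset K$ which is finitely generated over $\CC$. By expanding in a basis of $K$ over $K_0$, one sees that $\Fin(W,w)$ commutes with the extension from $K_0$ to $K$. So we assume that $K=\CC(S)$, with $S$ a normal projective variety.

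\subsubsection*{Step one: finiteness is boundedness at finitely many places}
Choose a smooth dense affine open set $S^\circ\subset S$ such that $\mathcal M$ extends to a vector bundle with relative connection on $X_0\times S^\circ$. Choose finitely many generators $\xi_l$ of its dual. The divisorial components $\Delta$ of $S\smallsetminus S^\circ$ define finitely many valuations $v_\Delta$ of $K$.

We claim that $a$ is finite along $W$ if and only if, for each $\Delta$, the valuations $v_\Delta$ of the Taylor coefficients of the $\langle\xi_l,z_a\rangle$ are bounded below. The condition is clearly necessary. Conversely, after multiplying $a$ by an element of $K^*$, we may assume that it extends over $S^\circ$. The Taylor coefficients then lie in $\cO(S^\circ)$. If they are bounded at each $\Delta$, they lie in $H^0(S,\cO_S(\nu\sum\Delta))$ for some $\nu$, and this space is finite dimensional.

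\subsubsection*{Step two: the forms attached to a place}
Fix $\Delta$. Replace it by a dense affine open subset along which $S$ and $\Delta$ are smooth, on which $\Delta$ has an equation $\lambda$, and which meets no other component of $S\smallsetminus S^\circ$. Completion along $\Delta$ gives an embedding $\cO(S^\circ)\subset\cO(\Delta)(\!(\lambda)\!)$ under which $v_\Delta=\ord_\lambda$. By Lemma~\ref{lem:wkb}, there are an \'etale $\cO(X_0\times\Delta)$-algebra $A$ and a root $\mu=\lambda^{1/e}$ such that $\mathcal M\otimes A(\!(\mu)\!)$ has a basis with connection matrix $\bigoplus_j(\omega_j\id+B_j)$.

Choose a closed point of $\Delta$ in the image of $\Spec A$, with completed local ring $\CC[\![p]\!]=\CC[\![p_1,\dots,p_r]\!]$. Choose a connected component $Y_\Delta$ of the fibre of $\Spec A$ above it. This is an affine variety \'etale over $X_0$. By \'etaleness, $A\to\cO(Y_\Delta)$ lifts uniquely to a morphism of $\cO(X_0\times\Delta)$-algebras $A\to\cO(Y_\Delta)[\![p]\!]$, which commutes with the $\partial_i$. We obtain expansions
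\[
\omega_j=\sum_{\nu>0}\sum_\alpha\mu^{-\nu}p^\alpha\,\omega_{j,\nu,\alpha},
\]
where the $\omega_{j,\nu,\alpha}$ are closed complex $1$-forms on $Y_\Delta$. For fixed $j$, let $\Omega_{\Delta,j}$ be a finite subset of these forms which generates the same $\cO(Y_\Delta)$-module as all of them.

We take for $Y$ a connected component of the fibre product over $X_0$ of all the $Y_\Delta$. The sets $\Omega_1,\dots,\Omega_m$ are the pull-backs of the $\Omega_{\Delta,j}$.

\subsubsection*{Step three: the bounded solutions}
Let $W\subset Y$ be a smooth subvariety through $y$, with formal coordinates $u$. Fix $\Delta$ and let $k$ be the fraction field of $\CC[\![p]\!]$. Then $K\subset k(\!(\mu)\!)$, and $\ord_\mu$ restricts to $e\,v_\Delta$. The series in $k(\!(\mu)\!)[\![u]\!]$ with bounded coefficients form the subring
\[
\mathcal B=k[\![u]\!](\!(\mu)\!).
\]
Taylor expansion along $W$ maps $A(\!(\mu)\!)$ into $\mathcal B$, so the basis of step two gives a basis of $\mathcal M\otimes\mathcal B$. Since the $\xi_l$ generate the dual of $\mathcal M$, the series $\langle\xi_l,z_a\rangle$ are all bounded if and only if $z_a\in\mathcal M\otimes\mathcal B$.

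Let $a_{\Delta,j}$ be the block components of $a$ in this basis at $y$. They have entries in $k(\!(\mu)\!)$ and \emph{do not depend on $W$}. The components of $z_a$ are
\[
g_j\,\Psi_j\,a_{\Delta,j},\qquad g_j=\exp\Bigl(-\int_y\omega_{j|W}\Bigr),
\]
where $\Psi_j$ is the fundamental solution of $d+B_j$ normalized at $y$. The matrix $\Psi_j$ is invertible over $k[\![u,\mu]\!]$. So $z_a$ is bounded if and only if $g_j\in\mathcal B$ whenever $a_{\Delta,j}\neq0$.

If $\omega_{j|W}=0$, then $g_j=1$. If $\omega_{j|W}\neq0$, the equation $dg=-g\,\omega_{j|W}$ has no nonzero solution in $\mathcal B$: the order in $\mu$ of the left-hand side is at least that of $g$, while the order of the right-hand side is smaller. Finally, $\omega_{j|W}=0$ if and only if all the forms of $\Omega_{\Delta,j}$ vanish on $W$. Together with step one, this gives
\[
\Fin(W,y)=\{a\in\mathcal M_y\mid a_{\Delta,j}=0\text{ for all }(\Delta,j)\notin J(W)\},
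\]
and the theorem follows.\qed

\section{The wild subgroup along subvarieties}

We can now prove the main result of this article.

\begin{theorem}\label{th:main}
Let $V$ be a connection on a smooth variety $X$, with differential Galois group $G$.
\begin{enumerate}
\item\label{main1} There is a dense open set $U\subset X$ such that $I_Z$ is normal in $G^\circ$ for every subvariety $Z$ which meets $U$.
\item\label{main2} Fix a projective embedding of $X$. There is an integer $d$ such that every subvariety $Z\subset X$ is contained in a closed subvariety $F\subset X$ of degree at most $d$ with the following properties. The connections $(V_{|Z})^\reg$ and $(V_{|F})^\reg$ have the same rank. Up to conjugacy, $I_Z$ is a normal subgroup of $I_F$, and $I_F/I_Z$ is a torus.
\end{enumerate}
\end{theorem}

In \S\ref{subsec:regpart} we treat the regular part of a single connection. In \S\ref{subsec:proof} we apply the result to $V\oplus T_G$.

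\subsection{Propagation of the regular part}\label{subsec:regpart}

\begin{proposition}\label{prop:key}
Let $T$ be a connection on $X$. There exist a variety $Y$ \'etale over $X$ and finitely many fibrations $q:Y\to B$ such that every smooth subvariety $Z\subset Y$ is contained in a fibre $F$ of one of them with
\[
(T_{|Z})^\reg=\bigl((T_{|F})^\reg\bigr)_{|Z}.
\]
This property is preserved when $Y$ is replaced by a dense open subset.
\end{proposition}

\begin{proof}
The last assertion follows from \S\ref{subsec:wild}. We may assume that $X$ is as in the conclusion of Theorem~\ref{th:good}. Let $\cT$ be given by Proposition~\ref{prop:deform}, and apply Theorem~\ref{th:transfer} to $\cT_L$ on an affine open subset of $X$. We get $Y$ and $\Omega_1,\dots,\Omega_m$.

For each $J\subset\{1,\dots,m\}$, let $q_J$ be the morphism attached to $\bigcup_{j\in J}\Omega_j$ by Lemma~\ref{lem:albanese}. Replace its target by the closure of its image, normalized in the algebraic closure of its function field inside $\CC(Y)$. This does not change the subvarieties on which $q_J$ is constant. After shrinking $Y$ and the targets, each $q_J$ is a fibration. We add the identity of $Y$ to the list, which takes care of points.

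Let $Z\subset Y$ be smooth of positive dimension, and set $J=J(Z)$. Then $Z$ lies in a fibre $F$ of $q_J$, and $J(F)=J$. Choose a general point $y\in Z$ and a smooth curve $C\subset Z$ through $y$ with a general tangent direction. Then $J(C)=J$ as well.

Let $a\in(T_{|Z})^\reg_y$. By Proposition~\ref{prop:finreg}\eqref{finreg1}, $a$ is finite along $C$. By Theorem~\ref{th:transfer}, it is finite along $F$. By Proposition~\ref{prop:finreg}\eqref{finreg2}, it belongs to $(T_{|F})^\reg_y$. The opposite inclusion is clear. Two subconnections of $T_{|Z}$ with the same fibre at $y$ are equal.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{subsec:proof}
Pass to a finite \'etale covering on which the Galois group is $G^\circ$. We denote this group by $G$ during the proof; it does not change under further \'etale morphisms. Apply Proposition~\ref{prop:key} to $V\oplus T_G$. Shrink $Y$ so that Lemma~\ref{lem:fixed} holds for $T_G$ and for each of the fibrations $q$.

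Let $Z\subset F\subset Y$ be as in Proposition~\ref{prop:key}. Then $V^{I_Z}=V^{I_F}$ and $T_G^{I_Z}=T_G^{I_F}$. Since $I_Z$ is admissible, Lemma~\ref{lem:chevalley} shows that $I_Z$ is normal in $I_F$, with commutative quotient. This quotient is generated by tori, so it is a torus.

By Lemma~\ref{lem:fixed}, $T_G^{G_F}$ is a $G$-submodule of $T_G$ which only depends on $q$. Let $N_q$ be the kernel of the action of $G$ on it. Then $N_q$ is normal in $G$, and
\begin{equation}\label{eq:Nq}
G_F\subset N_q,\qquad T_G^{G_F}=T_G^{N_q}.
\end{equation}
The subspace $\Lie I_F$ of $\fg$ is $G_F$-stable. By Lemma~\ref{lem:chevalley}, it is $N_q$-stable. We thus have a chain of connected groups, each normal in the next:
\[
I_Z\subset I_F\subset N_q^\circ\subset G.
\]
The first two are generated by tori. Lemma~\ref{lem:frattini} shows first that $I_F$ is normal in $G$, and then that $I_Z$ is so.

Let $U$ be the image of $Y$ in the original variety $X$. If a subvariety of $X$ meets $U$, any component of the inverse image of its smooth locus is a smooth subvariety of $Y$, \'etale over it. By \S\ref{subsec:wild}, the two have the same wild subgroup. This proves \eqref{main1}.

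The fibres $F$ of the finitely many $q$ form finitely many algebraic families. So the closures of their images in $X$ have bounded degree. Each $F$ is generically \'etale over its image. This proves \eqref{main2} for the subvarieties which meet $U$. Any other subvariety lies in one of the finitely many components of $X\smallsetminus U$. We apply the same argument to the smooth loci of these components, and we conclude by induction on the dimension.\qed

\section{Applications and examples}

\subsection{Semisimple groups}
When $G^\circ$ is semisimple, the equality $I_X=G^\circ$ means that none of its simple factors is regular. In this case we can control $G_Z^\circ$ itself. Outside a proper closed subset, this describes the special subvarieties which occur in the Ax--Schanuel theorem of \cite{BCFN}.

\begin{theorem}\label{th:semisimple}
Assume that $G^\circ$ is semisimple and that $I_X=G^\circ$. There exist a dense open set $U\subset X$ and finitely many algebraic families of subvarieties, each of which covers $U$, with the following properties.
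\begin{enumerate}
\item In each family, $\dim F$ and $\dim G_F$ do not depend on the member $F$.
\item Every subvariety $Z$ meeting $U$ lies in a member $F$ such that $G_Z^\circ=I_Z=G_F^\circ$. This group is normal in $G^\circ$.
\end{enumerate}
\end{theorem}

\begin{proof}
We keep the notation of \S\ref{subsec:proof}, so that $G$ is connected. Each simple ideal $\fg_i$ of $\fg$ defines an irregular connection $M_i$ with trivial determinant. Let $M'_i$ be the regular connection with the same monodromy \cite{Del}. Shrink $Y$ so that Lemma~\ref{lem:fixed} also holds for the connections $\Hom(M'_i,M_i)$.

Let $F$ be a fibre of $q$, and let $\fg_i\subset\Lie N_q$. By \eqref{eq:Nq} and Lemma~\ref{lem:chevalley}, $M_{i|F}$ is irreducible. Assume that it is regular. It is then isomorphic to $M'_{i|F}$, by an isomorphism which is unique up to a scalar. Lemma~\ref{lem:fixed} gives a subconnection $\mathcal L$ of rank one of $\Hom(M'_i,M_i)$. The horizontal morphism $\mathcal L\otimes M'_i\to M_i$ is an isomorphism on $F$, hence on $Y$. Taking determinants, we see that a power of $\mathcal L$ is regular. So $\mathcal L$ is regular, and so is $M_i$, a contradiction.

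Therefore $I_F$ acts nontrivially on each simple ideal of $\Lie N_q$. Being normal in $N_q^\circ$, it is equal to $N_q^\circ$. This group has no nontrivial torus quotient. For $Z\subset F$ as in Proposition~\ref{prop:key} we thus have $I_Z=I_F$, and all the inclusions $I_Z\subset G_Z^\circ\subset G_F^\circ\subset N_q^\circ$ are equalities. We take for $U$ the image of $Y$, and for the families the closures of the images of the fibres.
\end{proof}

\begin{corollary}\label{cor:simple}
Assume that $V$ is irregular and that $\fg$ is simple. There is a dense open set $U\subset X$ such that, for every subvariety $Z$ meeting $U$, either $G_Z$ is finite or $I_Z=G^\circ$. If the curves with finite Galois group do not cover a dense open subset of $X$, the second case holds for every such $Z$ of positive dimension.
\end{corollary}

\begin{proof}
The group $I_X$ is connected, normal and nontrivial, so it is equal to $G^\circ$ and Theorem~\ref{th:semisimple} applies. If $\dim Z>0$ and $G_Z$ is finite, the corresponding family covers $U$ by subvarieties of positive dimension with finite Galois group.
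\end{proof}

\subsection{Correspondences}

\begin{corollary}\label{cor:hecke}
Let $V$ be an irregular connection on a smooth curve $C$, with $\fg$ simple. There is a finite set $\Sigma$ of curves in $C\times C$ with the following property. Let $f_1,\dots,f_n:Z\to C$ be nonconstant morphisms from a smooth curve, such that no pair $(f_i,f_j)$ with $i\neq j$ has its image in a curve of $\Sigma$. Then the Galois group of $\bigoplus_if_i^*V$ contains $(G^\circ)^n$.
\end{corollary}

In other words, the solutions of $V$ evaluated at $f_1,\dots,f_n$ generate a field of transcendence degree $n\dim G$ over $\CC(Z)$. The set $\Sigma$ depends neither on $n$ nor on the degrees of the $f_i$.

\begin{proof}
The wild subgroup of $\mathrm{pr}_1^*V\oplus\mathrm{pr}_2^*V$ is $G^\circ\times G^\circ$, as one sees by restricting to the two factors. Let $U$ be given by Theorem~\ref{th:main} for this connection, and let $\Sigma$ be the set of curves in its complement. For $i\neq j$, the wild subgroup of $f_i^*V\oplus f_j^*V$ is normal in $G^\circ\times G^\circ$. It surjects onto both factors, since $f_i$ and $f_j$ are generically \'etale. So it is the whole product. We conclude by the lemma of Goursat, Kolchin and Ribet \cite[\S1.8]{Katz90}: a subalgebra of $\fg^n$ which surjects onto each product of two factors is $\fg^n$.
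\end{proof}

\subsection{A Lefschetz theorem without ampleness}

\begin{corollary}\label{cor:H1}
Assume that $V$ is irregular and that $\fg$ is simple. Let $M$ be a representation of $G$ with $M^{G^\circ}=0$. There is a dense open set $U\subset X$ such that the restriction
\[
H^1_\dR(X,M)\longrightarrow H^1_\dR(Z,M)
\]
is injective for every smooth subvariety $Z$ which meets $U$ and has infinite Galois group.
\end{corollary}

\begin{proof}
Let $0\to M\to T\to H^1_\dR(X,M)\otimes\cO_X\to0$ be the universal extension. Denote by $\widetilde G$ the Galois group of $V\oplus T$, and by $\widetilde I_Z$ its wild subgroups. Choose $U$ as in Theorem~\ref{th:main} for $V\oplus T$ and as in Corollary~\ref{cor:simple} for $V$.

For $Z$ as in the statement, $\widetilde I_Z$ is normal in $\widetilde G^\circ$ and surjects onto $G^\circ$. So $T^{\widetilde I_Z}$ is a $\widetilde G^\circ$-submodule which meets $M$ trivially. It embeds in the trivial module $T/M$, and is therefore fixed by $\widetilde G^\circ$. If a class $c$ vanishes on $Z$, it lifts to a vector of $T^{\widetilde I_Z}$. Averaging over $\widetilde G/\widetilde G^\circ$ gives a $\widetilde G$-invariant lift, so $c=0$.
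\end{proof}

\subsection{Sharpness}

\begin{example}[The regular case]\label{ex:legendre}
Let $V$ be the Gauss--Manin connection of the Legendre family on $C=\mathbb P^1\smallsetminus\{0,1,\infty\}$. The Galois group of $\mathrm{pr}_1^*V\oplus\mathrm{pr}_2^*V$ is $\mathrm{SL}_2\times\mathrm{SL}_2$. On each modular correspondence $Z$, the group $G_Z^\circ$ is a diagonal copy of $\mathrm{SL}_2$, which is not normal. These curves are Zariski dense and have unbounded degree. So $I_Z$ cannot be replaced by $G_Z^\circ$ in Theorem~\ref{th:main}, and Corollary~\ref{cor:hecke} fails for regular connections.
\end{example}

\begin{example}[The torus is needed]
Let $A$ be an elliptic curve, let $A^\natural$ be its universal vector extension, and let $\eta$ be an invariant form on $A^\natural$ which is nonzero on $\mathbb G_a$. There is no complete curve in $A^\natural$, since otherwise the extension would split. So, on any curve, the fibre coordinate of a local trivialization has a pole at some point at infinity. It follows that $d+\eta$ is irregular on every curve.

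On $X=A^\natural\times A^\natural$, let $V$ be the sum of the two pull-backs of $d+\eta$. For coprime integers $a,b$, let $Z$ be the kernel of $\pi:(x,y)\mapsto ax+by$. The connection $d+\pi^*\eta$ is trivial on $Z$. If $F\supset Z$ and $I_F=I_Z$, this connection is regular on $F$. Hence $\pi$ is constant on $F$, and $F=Z$. The degrees of the subvarieties $Z$ are unbounded, since this is true of their images in $A\times A$. So one cannot require $I_Z=I_F$ in Theorem~\ref{th:main}\eqref{main2}.
\end{example}

\begin{example}[Wild ramification]
The analogy between irregular singularities and wild ramification breaks down here. A Kloosterman sheaf of rank two on $\mathbb G_m$ over a finite field is wildly ramified and has geometric monodromy group $\mathrm{SL}_2$. Its two pull-backs to $\mathbb G_m\times\mathbb G_m$ become isomorphic on the graph of every power of Frobenius. So the $\ell$-adic analogue of Corollary~\ref{cor:hecke} is false.
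\end{example}

\begin{thebibliography}{99}

\bibitem{And} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024); arXiv:2107.08838.

\bibitem{BU} G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. \textbf{197} (2023).

\bibitem{BUr} G.~Baldi and D.~Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

\bibitem{BKKP} G.~Binyamini, A.~Kiro, G.~Kozma and J.~Pila, \emph{Counting Bessel zeros and applications}, arXiv:2610.28477.

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{CDK} E.~Cattani, P.~Deligne and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

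\bibitem{Del} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DR} B.~Dwork and P.~Robba, \emph{On ordinary linear $p$-adic differential equations}, Trans. Amer. Math. Soc. \textbf{231} (1977).

\bibitem{ES} H.~Esnault and C.~Sabbah, \emph{Good lattices of algebraic connections}, arXiv:1812.06278.

\bibitem{FW} G.~Faltings and G.~W\"ustholz, \emph{Einbettungen kommutativer algebraischer Gruppen und einige ihrer Eigenschaften}, J. reine angew. Math. \textbf{354} (1984).

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progress in Math. 236, Birkh\"auser, 2008.

\bibitem{Kas} M.~Kashiwara, \emph{Semisimple holonomic $\cD$-modules}, in: Topological field theory, primitive forms and related topics, Progress in Math. 160, Birkh\"auser, 1998, 267--271.

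\bibitem{Katz87} N.~Katz, \emph{On the calculation of some differential Galois groups}, Invent. Math. \textbf{87} (1987).

\bibitem{Katz90} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton Univ. Press, 1990.

\bibitem{Ked} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011); arXiv:1001.0544.

\bibitem{Moc} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011); arXiv:0803.1344.

\bibitem{Sab} C.~Sabbah, \emph{Wild twistor $\cD$-modules}, in: Algebraic analysis and around, Adv. Stud. Pure Math. 54, Math. Soc. Japan, 2009.

\bibitem{Was} W.~Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.

\end{thebibliography}
\end{document}
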